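\documentclass[english,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\ccc{{\mathcal C}}
\def\ttt{{\mathcal T}}
\def\indic{{\bf 1}}
\def\eps{\varepsilon}

\begin{document}
\title[Hyperscaling bounds for the long-range ERRW]{Hyperscaling bounds for the long-range Edge Reinforced Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Edge Reinforced Random Walk on $\Z^d$ with initial weights of order $a|i-j|^{-d-\sigma}$, $0<\sigma<d$. We prove that, unless the walk is transient, it visits $n$ sites before its first return with probability at most $Cn^{-(d-\sigma)/(d+\sigma)}$. It follows that the walk is recurrent at its critical point. For $\sigma<1$ we also show that the critical two-point function, summed over a box of side $L$, is at least $L^{\sigma}$ up to logarithms. Together these bounds give $\delta\le(d+2-\eta)/(d-2+\eta)$, the half of the hyperscaling relation which fails above an upper critical dimension, in every dimension and for arbitrarily small $\sigma$.
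\end{abstract}
\maketitle

Let $V$ be a countable set and let $(a_{i,j})_{i\ne j}$ be symmetric non-negative initial weights with $a_i:=\sum_ja_{i,j}<\infty$. The Edge Reinforced Random Walk (ERRW) is the process $(X_n)_{n\ge0}$ which, given the past, jumps from $X_n=i$ to $j$ with probability proportional to
\[
a_{i,j}+\#\big\{k<n:\ \{X_k,X_{k+1}\}=\{i,j\}\big\}.
\]

Sabot and Tarr\`es \cite{ST15} showed that the ERRW is a Vertex Reinforced Jump Process (VRJP) with Gamma conductances, and that its mixing field is a marginal of the $H^{2|2}$ sigma model, a toy model for the Anderson transition \cite{DSZ10}. For nearest-neighbour weights on $\Z^d$, both processes are recurrent at strong reinforcement \cite{DS10,ST15,ACK14}. If $d\ge3$ they are transient at weak reinforcement \cite{DSZ10,ST15,DST15}, and Poudevigne \cite{Pou} proved that there is only one transition. On $\Z^2$, polynomial decay of the mixing field was obtained by Merkl and Rolles \cite{MR09} for the ERRW, and by Sabot \cite{Sab} and Kozma and Peled \cite{KP} for the VRJP. By \cite{SZ19} it implies recurrence. Exponential decay in that case is the subject of the recent preprint \cite{WZ}. Disertori, Merkl and Rolles \cite{DMR} proved transience of the VRJP for slowly decaying long-range weights, and Basu, Dhar, Kozma and Velusamy \cite{BDKV} estimated the first return time of the ERRW in the localized regime.

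These works leave aside the behaviour at the critical point. There the Anderson transition is predicted to have no upper critical dimension \cite{TBT,BLRT}: its exponents should depend on $d$ however large $d$ is, and should obey the hyperscaling relations. Long-range models are a natural test, because weights of order $|i-j|^{-d-\sigma}$ give the effective dimension $2d/\sigma$ when $\sigma$ is small. For long-range percolation with $\sigma<1$, Hutchcroft \cite{H25} proved that the volume exponent $\delta$ takes the hyperscaling value $(d+\sigma)/(d-\sigma)$ if $\sigma>d/3$, and sticks to the mean-field value $2$ if $\sigma<d/3$.

We prove that the long-range ERRW has no such mean-field regime: the bound $\delta\le(d+\sigma)/(d-\sigma)$ holds for all $0<\sigma<d$. The reason is that a percolation cluster has a closed boundary, whereas a reinforced walk can always cross an edge leaving its trace. We turn this into a packing estimate for large excursions. We complete it by a lower bound on the two-point function, in the spirit of Simon and Lieb \cite{Simon,Lieb}. We do not obtain the matching bounds which would identify the exponents, and the method does not give hyperscaling for nearest-neighbour weights; see Remark~\ref{rk:open}.

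\section{Statement of the results}
\subsection{The mixing field and the effective conductances}
In this subsection $V$ is finite and $W=(W_{i,j})_{i\neq j}$ are symmetric non-negative conductances. When they define a connected graph, the mixing field rooted at $o\in V$ is the probability on $\{u\in\R^V:u_o=0\}$ given by
\[
\Q_o^W(du)=e^{-\sum_{\{i,j\}}W_{i,j}(\cosh(u_i-u_j)-1)}\sqrt{D(W,u)}\prod_{i\ne o}\frac{e^{-u_i}du_i}{\sqrt{2\pi}},
\]
where $D(W,u)=\sum_T\prod_{\{i,j\}\in T}W_{i,j}e^{u_i+u_j}$ and $T$ runs over spanning trees. A shift of variables shows that
\begin{equation}\label{root}
\E^{\Q_o^W}(F(u))\ \text{does not depend on $o$ if }F(u+c)=e^cF(u)\text{ for all }c\in\R.
\end{equation}

\begin{theoA}\label{thA}
\begin{enumerate}[(i)]
\item {\rm\cite{DF80}} Consider a process with finitely many states which returns infinitely often to its starting point. If the probability of a path depends only on its transition counts, the process is a mixture of Markov chains.
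\item {\rm\cite{ST15}} The ERRW on a finite graph started at $o$ is the mixture of the walks with conductances $W_{i,j}e^{u_i+u_j}$, where the $W_{i,j}$ are independent with laws $\Gamma(a_{i,j},1)$ and $u$ has law $\Q^W_o$.
\end{enumerate}
\end{theoA}

Let $B\subset V$ be non-empty, $U=V\setminus B$ and $b_i=\sum_{p\in B}W_{i,p}$. For $\beta\in\R^U$, let $H$ be the $U\times U$ matrix $\operatorname{diag}(\beta)-W$ and let $G=H^{-1}$. We set
\begin{equation}\label{nu}
\nu^W_B(d\beta)=\indic_{H>0}\,e^{-\frac12\langle1,H1\rangle-\frac12\langle b,Gb\rangle+\langle b,1\rangle}\frac{d\beta}{\sqrt{\det(2\pi H)}}.
\end{equation}
The \emph{effective conductances} between distinct points $p,q\in B$ are
\[
w^B_{p,q}=W_{p,q}+\sum_{i,j\in U}W_{p,i}G(i,j)W_{j,q}.
\]
We write $w_{x,y}$ when $B=\{x,y\}$, and we set $w_{x,x}=\infty$. The following facts are taken from \cite{STZ17,SZ19,LW20}, where our $\beta$ is denoted $2\beta$.

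\begin{theoA}\label{thB}
The measure $\nu^W_B$ is a probability with the following properties.
\begin{enumerate}[(i)]
\item For $\lambda\in\R_+^U$, with $r_i=\sqrt{1+2\lambda_i}$ on $U$ and $r_i=1$ on $B$,
\[
\E\big(e^{-\langle\lambda,\beta\rangle}\big)=e^{-\sum_{\{i,j\}}W_{i,j}(r_ir_j-1)}\prod_{i\in U}r_i^{-1}.
\]
\item (Elimination of $z\in U$.) The variable $X=1/\beta_z$ is distributed as the hitting time of $1$ by a Brownian motion with drift $\sum_jW_{z,j}$. Given $X$, the restriction of $G$ to $U\setminus\{z\}$ and the $w^B_{p,q}$ have the joint law associated with the conductances $W_{i,j}+XW_{i,z}W_{z,j}$ on $V\setminus\{z\}$.
\item Let $o\in B$ and let $u$ have law $\Q^W_o$. Then $\beta_i=\sum_jW_{i,j}e^{u_j-u_i}$, $i\in U$, has law $\nu^W_B$. Given $\beta$, the restriction of $u$ to $B$ has law $\Q_o^{w^B}$.
\end{enumerate}
\end{theoA}

Our basic observable is the half moment $\tau^W(x,y):=\E^{\Q^W_x}(e^{u_y/2})$. By (iii), $\tau^W(x,y)=\E\,m(w_{x,y})$, where, for a standard Gaussian variable $\mathcal N$,
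\begin{equation}\label{m}
m(w)=\sqrt{\frac w{2\pi}}\int_\R e^{-w(\cosh t-1)}dt=\E\sqrt{\frac{w}{w+\mathcal N^2/4}}.
\end{equation}
Thus $m$ is a Bernstein function with $m(0)=0$ and $m\le1$. Moreover $m(w)\le C\sqrt w\log(2/w)\le C'w^{1/4}$ for $w\le1$.

\subsection{Main results}
Fix $d\ge1$ and $0<\sigma<d$. We write $|x|$ for the sup norm and $\Lambda_L=[-L,L]^d\cap\Z^d$. Let $J$ be a symmetric probability on $\Z^d\setminus\{0\}$ such that $J(x)|x|^{d+\sigma}$ is bounded above and below by positive constants. We consider the ERRW on $\Z^d$ started at $0$, with
\[
a_{i,j}=aJ(j-i),\qquad a>0.
\]
Let $T$ be the first return time to $0$ and let $\ccc=\{X_k:0<k<T\}$. We set
\[
p_n=\P(|\ccc|\ge n),\qquad \theta(a)=\P(T=\infty),\qquad \alpha=\frac{d-\sigma}{d+\sigma}.
\]
At its $k$-th visit to $x\neq0$ the walk jumps to $0$ with probability at least $aJ(x)/(a+2k)$. Hence $|\ccc|=\infty$ a.s.\ on $\{T=\infty\}$, and $\theta=\lim p_n$. We call the walk recurrent if $\theta=0$ and transient otherwise.

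\begin{thm}\label{th1}
For every $a_0>0$ there is $K=K(J,a_0)<\infty$ such that, for all $a\ge a_0$ and $n\ge1$,
\[
\P(|\ccc|\ge n)\le 2\theta(a)+Kn^{-\frac{d-\sigma}{d+\sigma}}.
\]
\end{thm}

\begin{thm}\label{th2}
There is $a_c\in(0,\infty)$ such that the walk is transient if and only if $a>a_c$. In particular it is recurrent at $a_c$, where $p_n\le Kn^{-\alpha}$, and $\theta(a)\to0$ as $a\downarrow a_c$.
\end{thm}

For a finite set $\Lambda\subset\Z^d$, let $\tau_\Lambda(x,y)$ be the average of $\tau^W(x,y)$ over the Gamma conductances of the edges inside $\Lambda$. It increases with $\Lambda$ (Lemma~\ref{mono} below), and we set $\tau(x)=\sup_\Lambda\tau_\Lambda(0,x)$.

\begin{thm}\label{th3}
Assume $\sigma<1$ and $a=a_c$. There are $c,C>0$ such that, for all $L\ge2$,
\[
cL^\sigma\le\sum_{x\in\Lambda_L}\tau(x)\le C(\log L)^3\;\E\,|\ccc\cap\Lambda_{4L}|.
\]
\end{thm}

\begin{coro}\label{cor}
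Assume $\sigma<1$ and $a=a_c$. For all $n,L\ge2$,
\begin{gather}
c\,\frac{n^{\sigma/d}}{(\log n)^3}\le\E\big(|\ccc|\wedge n\big)\le Cn^{2\sigma/(d+\sigma)},\label{sandwich}\\
\P\big(|\ccc|\ge L^{(d+\sigma)/2}\big)^2\le C(\log L)^3L^{-d}\sum_{x\in\Lambda_L}\P(x\in\ccc),\label{hyper}\\
L^{-d}\sum_{x\in\Lambda_L}\tau(x)\le C(\log L)^3L^{-d\alpha}.\label{decay}
\end{gather}
\end{coro}
\begin{proof}
Theorem~\ref{th2} gives the upper bound in \eqref{sandwich}, since $\E(|\ccc|\wedge n)=\sum_{i\le n}p_i$. It also bounds the left side of \eqref{hyper} by $CL^{\sigma-d}$. The rest follows from Theorem~\ref{th3} and from $|\ccc\cap\Lambda_L|\le|\ccc|\wedge|\Lambda_L|$.
\end{proof}

\begin{rmk}
Suppose that at $a_c$ we have $p_n=n^{-1/\delta+o(1)}$ and $\E|\ccc\cap\Lambda_L|=L^{2-\eta+o(1)}$. Then, for $\sigma<1$,
\[
\frac d{d-\sigma}\le\delta\le\frac{d+\sigma}{d-\sigma}\le\frac{d+2-\eta}{d-2+\eta}.
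\]
So $\delta-1$ is of exact order $\sigma/d$ as $\sigma/d\to0$, and $\delta$ does not become constant in large effective dimension. For percolation, the opposite inequality $\delta\ge(d+2-\eta)/(d-2+\eta)$ holds in general \cite{H21}, and it is strict in the mean-field regime. Theorem~\ref{th2} is the counterpart of Berger's continuity theorem for long-range percolation \cite{Berger}.
\end{rmk}

We will use the following observation several times. Suppose that an event and its complement are both, up to null sets, disjoint unions of cylinders. By Fatou's lemma applied to both, the probability of the event passes to the limit as soon as the probabilities of finite paths do. For instance, $p_n$ is continuous in $a$.

\section{Proof of Theorem~\ref{th1}}
In this section $a\ge a_0$, and constants depend only on $J$ and $a_0$.

\subsection{An a priori estimate}
For $0<q<1$, the probability that $\ccc$ meets an independent Bernoulli set of density $q$ is
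\[
M(q):=1-\E\big((1-q)^{|\ccc|}\big)=\sum_{i\ge1}q(1-q)^{i-1}p_i .
\]
The next lemma says that, if excursions of size $k$ are too likely, most of them are in fact much larger.

\begin{lem}\label{apriori}
For all $k\ge1$, $0<q<1$ and $0<\eps\le\frac12$,
\[
M(q)\ge(1-C\eps)\,p_{2k}-\frac C\eps\sqrt{\frac{p_k}{q\,k^{1+\alpha}}}.
\]
\end{lem}

\begin{proof}
Let $\ell=\lceil k^{2/(d+\sigma)}\rceil$, so that $\ell^d\ge k^{1+\alpha}$, and let $N$ be a large multiple of $\ell$. We work on the torus $(\Z/N\Z)^d$. An edge with displacement $x$, $|x|<N/2$, has initial weight $aJ(x)$, and the other edges have weight $0$. The total weight $A$ at a vertex tends to $a$ as $N\to\infty$. Until the last line of the proof, $p_n$ refers to the ERRW on the torus.

Let $\Xi$ be a uniformly chosen set of $\lfloor qN^d\rfloor$ vertices, called marks. We generate excursions $\gamma_1,\gamma_2,\dots$ which share their reinforcement. Each one starts along an oriented edge leaving a mark, chosen with probability proportional to its current weight. It then follows the ERRW rule until it reaches a mark.

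Glue the marks into a single state, and record the oriented edges as additional states. The normalization at the $j$-th departure from $\Xi$ is $A|\Xi|+2(j-1)$, and at the $j$-th departure from any other vertex it is $A+2j-1$. So the probability of a path depends only on its transition counts. By Theorem~\ref{thA}(i), given $\Xi$ and a random environment $\omega$, the $\gamma_j$ are i.i.d.\ excursions of a Markov chain.

Let $s_j$ be the starting point of $\gamma_j$. We call $\gamma_j$ a \emph{crossing} if it does not end at $s_j$. The probability $\mu$ of this event does not depend on $j$. Considering $\gamma_1$, we see that $\mu\to M(q)$ as $N\to\infty$.

We use the first $I=\lfloor\eps^2|\Xi|\rfloor$ excursions. Let $U_j$ be the set of unmarked vertices visited by $\gamma_1,\dots,\gamma_{j-1}$. Say that $s_j$ is \emph{new} if it is not an endpoint of one of these excursions. The marks which are not new have total weight at most $2I(A+1)$, so $s_j$ is new with probability at least $1-C\eps^2$.

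If $s_j$ is new, then $\gamma_j$ is an ordinary ERRW started at $s_j$ until its first entrance, at a positive time, into $U_j\cup\Xi$. Indeed, the previous excursions have not reinforced any edge at the vertices from which it steps before that time. Define the events
\begin{align*}
E_{j,r}&=\{s_j\text{ is new, and }\gamma_j\text{ visits at least $r$ vertices other than $s_j$ before this entrance}\},\\
F_j&=\{s_j\text{ is new, and the entrance point is not }s_j\}.
\end{align*}
Then $\P(E_{j,r})\le p_r$, and
\begin{equation}\label{dicho}
\P(E_{j,2k})+\P(F_j)\ge(1-C\eps^2)p_{2k}.
\end{equation}

\smallskip\noindent\emph{Step 1: an excursion which meets an earlier one is usually a crossing.}
Let $h_s(z)$ be the probability, in the environment $\omega$, that the first mark reached from $z$ is $s$. Let $F_j'$ be the event that, for some $i<j$, $s_i\neq s_j$ and $\gamma_i$ visits $\{h_{s_j}>\eps\}$.

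On $F_j\setminus F'_j$, the entrance point $z$ satisfies $h_{s_j}(z)\le\eps$. By the Markov property, $\gamma_j$ is then a crossing with conditional probability at least $1-\eps$. Hence $\P(F_j\setminus F_j')\le\mu/(1-\eps)$.

Given $\Xi$ and $\omega$, the excursion $\gamma_i$ is independent of $s_j$. The Markov property, now applied to $\gamma_i$, gives
\[
\P(F_j')\le\frac1\eps\sum_{i<j}\P(s_i\ne s_j,\ \gamma_i\text{ ends at }s_j)=\frac{j-1}\eps\,\mu\,\frac{A+1}{A|\Xi|+2}\le C\eps\mu .
\]
In the equality we used exchangeability to take $(i,j)=(1,2)$, and then the reinforcement rule. Therefore $\P(F_j)\le(1+C\eps)\mu$. With $\rho:=I^{-1}\sum_{j\le I}\P(E_{j,2k})$, \eqref{dicho} yields
\begin{equation}\label{step1}
\mu\ge(1-C\eps)p_{2k}-\rho.
\end{equation}

\smallskip\noindent\emph{Step 2: there is no room for many large excursions which avoid each other.}
On $E_{j,r}$, let $x_{j,r}$ be the $r$-th vertex discovered by $\gamma_j$. Set $\Gamma_j=\{x_{j,k+1},\dots,x_{j,2k}\}$ on $E_{j,2k}$, and $\Gamma_j=\emptyset$ otherwise.

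On its first arrival at $x_{j,r}$, the walk jumps into $U_j$ with probability $\sum_{y\in U_j}a_{x_{j,r},y}/(A+1)$. For $k<r\le2k$ these jumps define disjoint events contained in $E_{j,k}$. Hence
\begin{equation}\label{energy}
\E\Big(\sum_{x\in\Gamma_j}\sum_{y\in U_j}a_{x,y}\Big)\le(A+1)\,p_k .
\end{equation}

Partition the torus into cubes $Q$ of side $\ell$, and let $Z_Q=\sum_{j\le I}|\Gamma_j\cap Q|$. Distinct points of the same cube satisfy $a_{x,y}\ge ca\ell^{-d-\sigma}\ge c'ak^{-2}$. Also $\Gamma_i\subset U_j$ for $i<j$. So \eqref{energy} gives
\[
\E\sum_QZ_Q^2\le\sum_{j\le I}\Big(\E|\Gamma_j|^2+2\,\E\sum_Q|\Gamma_j\cap Q|\,|U_j\cap Q|\Big)\le CIk^2p_k .
\]
On the other hand, $\E\sum_QZ_Q=Ik\rho$. By the Cauchy--Schwarz inequality,
\[
(Ik\rho)^2\le C(N/\ell)^dIk^2p_k,\qquad\text{hence}\qquad\rho^2\le\frac{Cp_k}{\eps^2qk^{1+\alpha}}
\]
for large $N$. We insert this in \eqref{step1} and let $N\to\infty$.
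\end{proof}

\subsection{Iteration of the estimate}
Let $\chi_n=\sum_{i\le n}p_i$ and $D=2+1/(1-\alpha)$. Say that $n$ is \emph{$h$-good} if
\[
n^\alpha p_n\ge h\qquad\text{and}\qquad\chi_n\le Dnp_n .
\]
We claim that there is $K$ with the following property: if $h\ge K$ and $n$ is $h$-good, then $n'=\lceil nh^{1/4}\rceil$ is $2h$-good and
\begin{equation}\label{iter}
p_{n'}\ge(1-Ch^{-1/8})\,p_n .
\end{equation}

Apply Lemma~\ref{apriori} with $k=\lfloor n/2\rfloor$, $q=n^{-1}h^{-1/2}$ and $\eps=h^{-1/8}$. Since $kp_k\le\chi_n$, we have $p_k\le3Dp_n$. Since $n^{-\alpha}\le p_n/h$,
\[
\frac{p_k}{\eps^2qk^{1+\alpha}}\le Ch^{3/4}n^{-\alpha}p_n\le Ch^{-1/4}p_n^2 .
\]
Thus $M(q)\ge(1-Ch^{-1/8})p_n$. Moreover $\chi_{n'}\le(Dn+n')p_n$, so
\[
M(q)\le q\chi_{n'}+p_{n'}\le Ch^{-1/4}p_n+p_{n'}.
\]
This proves \eqref{iter}. If $K$ is large, then $p_{n'}\ge p_n/2$ and $Dn\le n'/2$. It follows that $\chi_{n'}\le3n'p_{n'}\le Dn'p_{n'}$ and that $(n')^\alpha p_{n'}\ge h^{1+\alpha/4}/2\ge2h$. The claim is proved.

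If $p_n<Kn^{-\alpha}$ for all $n$, the theorem holds. Otherwise, let $n_0$ be the first integer with $p_{n_0}\ge Kn_0^{-\alpha}$. Then
\[
\chi_{n_0}\le p_{n_0}+\frac{Kn_0^{1-\alpha}}{1-\alpha}\le Dn_0p_{n_0},
\]
so $n_0$ is $K$-good. Iterating \eqref{iter}, we get, for $K$ large enough,
\begin{equation}\label{crit}
\theta\ge p_{n_0}\prod_{j\ge0}\big(1-C(2^jK)^{-1/8}\big)\ge\tfrac12p_{n_0}.
\end{equation}
Hence $p_n\le2\theta$ for $n\ge n_0$, while $p_n<Kn^{-\alpha}$ for $n<n_0$. This proves Theorem~\ref{th1}. \qed

\section{Proof of Theorems~\ref{th2} and~\ref{th3}}
The first three subsections concern an arbitrary finite set $V$.

\subsection{Moments and monotonicity of the effective conductances}

\begin{lem}\label{paths}
Let the $W_e$ be independent with laws $\Gamma(a_e,1)$, and let $x\ne y$. Then
\[
\E(w_{x,y})=a_x\,\P_x(\text{the ERRW hits $y$ before returning to }x),\qquad\E(w_{x,y}^2)\le a_x(a_x+1).
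\]
\end{lem}
\begin{proof}
By the Neumann series, $w_{x,y}$ is the sum of $\prod_eW_e^{N_e}\prod_z\beta_z^{-n_z}$ over the paths from $x$ to $y$ whose interior avoids $\{x,y\}$. Here $N_e$ counts the traversals of $e$, and $n_z$ counts the visits to the interior vertex $z$.

For $n\ge1$, write $\beta^{-n}=\int_0^\infty e^{-\lambda\beta}\lambda^{n-1}d\lambda/\Gamma(n)$ and apply Theorem~\ref{thB}(i). For $e=\{i,j\}$,
\[
\E\big(W_e^{N}e^{-W_e(r_ir_j-1)}\big)=a_e(a_e+1)\cdots(a_e+N-1)\,(r_ir_j)^{-a_e-N}.
\]
So the integrals over the $\lambda_z$ factorize, with integrands $\lambda_z^{n_z-1}(1+2\lambda_z)^{-n_z-(a_z+1)/2}/\Gamma(n_z)$. The expected weight of the path is therefore
\[
\frac{\prod_ea_e(a_e+1)\cdots(a_e+N_e-1)}{\prod_z(a_z+1)(a_z+3)\cdots(a_z+2n_z-1)},
\]
which is $a_x$ times its probability for the ERRW. For a pair of paths, the same computation gives $a_x(a_x+1)$ times the probability that two successive walks from $x$, sharing their reinforcement, follow these paths.
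\end{proof}

Let $v\cdot v'=v_0v'_0-v_1v_1'-v_2v_2'$ on $\R^3$, and let $\mathbb H^2=\{v:v\cdot v=1,\ v_0>0\}$. On $\mathbb H^2$ we have $v\cdot v'\ge1$. For $v\in(\mathbb H^2)^B$, set
\[
\mathcal E(v)=\sum_{\{p,q\}\subset B}w^B_{p,q}\,(v_p\cdot v_q-1),\qquad Z^W(v)=\E^{\nu^W_B}\big(e^{-\mathcal E(v)}\big).
\]

\begin{lem}\label{mono}
$Z^W(v)$ is non-increasing in each conductance. Consequently, $\E(w_{x,y})$ and $\tau^W(x,y)$ are non-decreasing in each conductance.
\end{lem}
\begin{rmk}
The statement on $\tau^W$ is a case of Poudevigne's monotonicity theorem \cite{Pou}. The reduction to two vertices used below comes from there.
\end{rmk}
\begin{proof}
Fix an edge $e$ and eliminate the vertices of $U\setminus e$. This adds to the remaining conductances quantities whose joint law does not depend on $W_e$. We may therefore assume $U\subset e$. The case $U=\emptyset$ is clear.

For $z\in U$, let $h_z=\sum_{p\in B}W_{z,p}v_p$ and $\|h_z\|=\sqrt{h_z\cdot h_z}$. Up to a term which does not depend on $W_e$, $\mathcal E(v)$ equals
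\[
\tfrac12\sum_{i,j\in U}G(i,j)\,(h_i\cdot h_j-b_ib_j).
\]

If $U=\{z\}$, then $e=\{z,p\}$ with $p\in B$. By \eqref{nu}, $Z^W(v)$ is proportional to $e^{b_z-\|h_z\|}$. This is non-increasing in $W_{z,p}$, because $v_p\cdot h_z\ge\|h_z\|$.

If $U=e=\{z,z'\}$, then \eqref{nu} shows that $Z^W(v)$ is proportional to $\E(e^{-\kappa w})$. Here $\kappa=h_z\cdot h_{z'}/(\|h_z\|\|h_{z'}\|)-1\ge0$, and $w$ is the effective conductance between the ends of a path with three edges of conductances $\|h_z\|,W_e,\|h_{z'}\|$. (If $h_z$ or $h_{z'}$ vanishes, $Z^W(v)$ does not depend on $W_e$.)

On a path, the increments of $u$ are independent, so the law of their sum is invariant under permutations of the conductances. By Theorem~\ref{thB}(iii), this sum has density
\[
e^{-t/2}\,\E\big(\sqrt{w/2\pi}\,e^{-w(\cosh t-1)}\big),
\]
which determines the law of $w$ by injectivity of the Laplace transform. So we may move $W_e$ to an end of the path, and the previous case applies.

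Finally, taking $B=\{x,y\}$ shows that $\E(1-e^{-\kappa w_{x,y}})$ is non-decreasing in $W$ for every $\kappa\ge0$. The last assertion follows, since $w\mapsto w$ and $m$ are Bernstein functions.
\end{proof}

\subsection{A Simon--Lieb inequality}
We expand over the path joining two points in a spanning tree, as in \cite{DS10}, but we stop the path at its first exit from a given set.

\begin{lem}\label{lieb}
Let the conductances $W_{i,j}$, $i\ne j\in V$, be positive independent random variables. For $S\subset V$, let $\tau_S$ be the average of $\tau^W$ for the graph induced on $S$. If $o\in S$ and $y\notin S$, then
\[
\tau_V(o,y)\le\sum_{x\in S}\sum_{x'\notin S}\tau_S(o,x)\,\E\big(m(W_{x,x'})\big)\,\tau_V(x',y).
\]
\end{lem}

\begin{proof}
We fix $W$ until Step 3. Given $u$, let $\ttt$ be the random spanning tree with edge weights $W_{i,j}e^{u_i+u_j}$.

\smallskip\noindent\emph{Step 1: expansion.}
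Let $\gamma$ be a self-avoiding path in $S$ from $o$ to $x$, with vertex set $B$, and let $U=V\setminus B$. Define $\beta$ on $U$ as in Theorem~\ref{thB}(iii). The Schur complement on $B$ of the weighted Laplacian has conductances $w^B_{p,q}e^{u_p+u_q}$. So, by the matrix-tree theorem,
\[
\P(\gamma\subset\ttt\mid u)=D(w^B,u_{|B})^{-1}\prod_{\{p,q\}\in\gamma}W_{p,q}e^{u_p+u_q}.
\]
We also have the Gaussian identity, with $s_o=0$,
\[
D(w^B,u_{|B})^{-1/2}=\int e^{-\frac12\sum_{\{p,q\}}w^B_{p,q}e^{u_p+u_q}(s_p-s_q)^2}\prod_{p\in B\setminus\{o\}}\frac{ds_p}{\sqrt{2\pi}} .
\]
Let $v_p\in\mathbb H^2$ be the point with horospherical coordinates $(u_p,s_p)$, so that
\[
v_p\cdot v_q=\cosh(u_p-u_q)+\tfrac12e^{u_p+u_q}(s_p-s_q)^2 .
\]
Theorem~\ref{thB}(iii) then gives, for every function $F\ge0$ of $\beta$,
\begin{equation}\label{spin}
\E^{\Q^W_o}\big(e^{u_x/2}\,\P(\gamma\subset\ttt\mid u)\,F\big)=\int\E^{\nu^W_B}\big(Fe^{-\mathcal E(v)}\big)\,\rho_\gamma(dv),
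\end{equation}
where
\[
\rho_\gamma(dv)=e^{u_x/2}\prod_{\{p,q\}\in\gamma}W_{p,q}e^{u_p+u_q}\prod_{p\in B\setminus\{o\}}\frac{e^{-u_p}du_p\,ds_p}{2\pi}.
\]
Take $F=1$, work on the graph induced on $S$, and sum over $\gamma$. Lemma~\ref{mono} allows us to put back the other edges, and we get
\begin{equation}\label{resum}
\sum_{\gamma:\,o\to x,\ \gamma\subset S}\int Z^W(v)\,\rho_\gamma(dv)\le\tau^{W_{|S}}(o,x).
\end{equation}

We now decompose according to the path from $o$ to $y$ in $\ttt$, up to its first exit from $S$. Given $u$ and $\gamma\subset\ttt$, Wilson's algorithm \cite[Chapter 4]{LP} shows that the path from $y$ enters $B$ through the edge $(x',x)$ with probability
\[
h=G(y,x')W_{x',x}e^{u_x-u_y}.
\]
Since $h\le\sqrt h$, we have $e^{u_y/2}h\le e^{u_x/2}\sqrt{W_{x,x'}G(x',y)}$. By \eqref{spin},
\begin{equation}\label{expand}
\tau^W(o,y)\le\sum_{x\in S,\ x'\notin S}\ \sum_{\gamma:\,o\to x,\ \gamma\subset S}\int\E^{\nu^W_B}\Big(\sqrt{W_{x,x'}G(x',y)}\;e^{-\mathcal E(v)}\Big)\rho_\gamma(dv).
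\end{equation}

\smallskip\noindent\emph{Step 2: decoupling.}
Let $\xi\in\R_+^U$ be non-zero, with $\xi_j\le W_{x,j}$ for all $j$. Consider the auxiliary graph on $U\cup\{x\}$ with conductances $W$ inside $U$ and $\xi_j$ on the edge $\{x,j\}$. Let $\Phi$ be the half moment between $x$ and $y$ in this graph. We claim that
\begin{equation}\label{decouple}
\E^{\nu^W_B}\Big(\Big(\sum_{j\in U}\xi_jG(j,y)\Big)^{1/2}e^{-\mathcal E(v)}\Big)\le Z^W(v)\,\Phi .
\end{equation}

We argue by induction on $|U|$. If $|U|\ge2$, eliminate some $z\in U\setminus\{y\}$ and let $X=1/\beta_z$. Since $G(z,y)=X\sum_{j\in U\setminus\{z\}}W_{z,j}G(j,y)$, the vector $\xi$ is replaced by $\xi_j+X\xi_zW_{z,j}$. This is at most the new conductance between $x$ and $j$.

By induction, the conditional expectation given $X$ is at most $Z_X\Phi_X$, where $Z_X$ and $\Phi_X$ are computed with the new conductances. By Lemma~\ref{mono}, $Z_X$ is non-increasing in $X$ and $\Phi_X$ is non-decreasing in $X$. Hence
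\[
\E(Z_X\Phi_X)\le Z^W(v)\,\E(\Phi_X).
\]
Eliminating $z$ in the auxiliary graph gives $\Phi=\E(\Phi_{X'})$, where $X'$ is the hitting time for the smaller drift $\xi_z+\sum_{j\in U}W_{z,j}$. As $X'$ stochastically dominates $X$, we get $\E(\Phi_X)\le\Phi$.

If $U=\{y\}$, the same argument applies with $z=y$, $Z_X=e^{-\mathcal E(v)}$ and $\Phi_X=\sqrt{\xi_yX}$. This proves \eqref{decouple}.

\smallskip\noindent\emph{Step 3: averaging.}
We use \eqref{decouple} with $\xi=W_{x,x'}\indic_{x'}$. The vertex $x$ is then a leaf of the auxiliary graph, so $\Phi=m(W_{x,x'})\,\tau^{W_{|U}}(x',y)$.

The measure $\rho_\gamma$ depends only on the conductances of $\gamma$, and $\Phi$ does not depend on them. In the other conductances, $Z^W(v)$ is non-increasing and $\Phi$ is non-decreasing. By Harris' inequality, the average of $\Phi\int Z^Wd\rho_\gamma$ is at most
\[
\E\Big(\int Z^Wd\rho_\gamma\Big)\,\E\big(m(W_{x,x'})\big)\,\tau_U(x',y).
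\]
Since $\tau_U\le\tau_V$, we conclude by \eqref{expand} and \eqref{resum}.
\end{proof}

\subsection{From half moments to hitting probabilities}
For a single pair of points, $\E\,m(w_{x,y})$ can be much larger than $\E(w_{x,y})$. After summation over all pairs in a set, only a logarithmic factor is lost.

\begin{lem}\label{harnack}
There is an absolute constant $C$ such that, for every connected graph and every $\Lambda\subset V$ with $n=|\Lambda|\ge2$,
\[
\sum_{x,y\in\Lambda}\tau^W(x,y)\le C(\log n)^3\sum_{x,y\in\Lambda}\E(1\wedge w_{x,y}).
\]
\end{lem}

\begin{proof}
Let $u$ have law $\Q^W_o$. Given $u$, let $s$ be the Gaussian free field with conductances $W_{i,j}e^{u_i+u_j}$ and $s_o=0$. For $x\ne y$, set
\[
t=u_x-u_y,\qquad\zeta=e^{(u_x+u_y)/2}(s_x-s_y).
\]
The effective resistance between $x$ and $y$ is $1/(w_{x,y}e^{u_x+u_y})$. So, given $u$, $\zeta$ is a centered Gaussian variable with variance $1/w_{x,y}$. Moving the root to $y$ by \eqref{root} and using Theorem~\ref{thB}(iii), we get, for $F\ge0$,
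\begin{equation}\label{pair}
\E\big(e^{(u_x+u_y)/2}F(t,\zeta)\big)=\E\iint F(t,\zeta)\,\frac{w_{x,y}}{2\pi}\,e^{-w_{x,y}(\cosh t-1+\zeta^2/2)}\,dt\,d\zeta .
\end{equation}
For $x=y$, we use instead $\E(e^{u_x})=1$.

Let $R=4\log n+2$. For $(r,\xi)\in\R^2$, define
\begin{align*}
f(r,\xi)&=\sum_{x\in\Lambda}e^{(u_x-r)/2}\,\indic\{0\le u_x-r\le R+1,\ |s_x-\xi|\le2e^{-r}\},\\
g(r,\xi)&=\sum_{y\in\Lambda}\indic\{0\le u_y-r\le1,\ |s_y-\xi|\le e^{-r}\}.
\end{align*}
We use the scalar product $(f,g)=\E\iint fg\,e^{2r}dr\,d\xi$. Let $\Sigma$ and $\Sigma'$ be the sums on the left and on the right in the statement.

Integrating first over $\xi$ and then over $r$, we find $(f,f)\le4(R+1)\Sigma$.

A pair $(x,y)$ contributes to $\iint g^2e^{2r}$ only if $|t|\le1$ and $|\zeta|\le2e$, and it then contributes at most $2e^{(u_x+u_y)/2}$. By \eqref{pair} and $m\le1$, it follows that $(g,g)\le C\Sigma'$.

Suppose now that $0\le t\le R$ and $|\zeta|\le e^{t/2}$, the latter meaning $|s_x-s_y|\le e^{-u_y}$. Then $x$ is counted in $f$ whenever $y$ is counted in $g$. So the pair contributes at least $e^{(u_x+u_y)/2}$ to $\iint fge^{2r}$. Write $w=w_{x,y}$, and restrict the integral in \eqref{pair} to $|\zeta|\le w^{-1/2}$ and to
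\[
t\in[\log\tfrac1w,\log\tfrac1w+1]\ \text{ if }e^{1-R}\le w\le1,\qquad t\in[0,w^{-1/2}]\ \text{ if }w>1 .
\]
This gives
\[
(f,g)\ge c\sum_{x,y\in\Lambda}\E\big((1\wedge\sqrt{w_{x,y}})\,\indic_{w_{x,y}\ge e^{1-R}}\big)\ge cn .
\]
By the bounds following \eqref{m}, $m(w)\le CR(1\wedge\sqrt w)$ if $w\ge e^{1-R}$, and $m(w)\le C/n$ otherwise. Hence $\Sigma\le CR\,(f,g)$. The Cauchy--Schwarz inequality gives $\Sigma^2\le CR^3\,\Sigma\,\Sigma'$, which is the result.
\end{proof}

\subsection{Back to the $\Z^d$ lattice}
Let the $W_{i,j}$, $i\neq j\in\Z^d$, be independent with laws $\Gamma(aJ(j-i),1)$. Since $m(w)\le Cw^{1/4}$, we have, uniformly for bounded $a$,
\begin{equation}\label{edge}
\E\,m(W_{i,j})\le CaJ(j-i).
\end{equation}
For a finite set $S$ and $o\in S$, define, as Duminil-Copin and Tassion do for percolation \cite{DCT},
\[
\varphi_a(S,o)=\sum_{x\in S}\sum_{x'\notin S}\tau_S(o,x)\,\E\,m(W_{x,x'}).
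\]
By \eqref{edge} and dominated convergence, this is a continuous function of $a$.

Given a finite set $\Lambda\ni0$, contract its complement to a point $\partial$, adding the conductances of the edges which are merged. Let $w_\Lambda$ be the effective conductance between $0$ and $\partial$, and let $\tau^\partial_\Lambda(x)$ be the averaged half moment between $x$ and $\partial$. By Lemma~\ref{paths},
\begin{equation}\label{wired}
\E(w_{\Lambda_L})\downarrow a\theta(a)\ \text{ as }L\to\infty,\qquad\E(w_{\Lambda_L}^2)\le a(a+1).
\end{equation}

\begin{lem}\label{criterion}
If $\theta(a)>0$, then $\varphi_a(S,o)\ge1$ for all finite $S$ and all $o\in S$.
\end{lem}
\begin{proof}
For $R\ge0$, let $F(R)$ be the supremum of $\tau^\partial_\Lambda(x)$ over all finite $\Lambda$ and all $x$ with $x+\Lambda_R\subset\Lambda$. Set $F(R)=1$ for $R<0$. The function $F$ is non-increasing. By \eqref{wired} and the Paley--Zygmund inequality, its limit $F(\infty)$ is positive.

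Apply Lemma~\ref{lieb} with $y=\partial$ and a translate of $S$. For the edges to $\partial$, use the subadditivity of $m$. We get, for large $R$,
\[
F(R)\le\sum_{x\in S}\sum_{x'\notin S}\tau_S(o,x)\,\E\big(m(W_{x,x'})\big)\,F(R-|x'-o|).
\]
Letting $R\to\infty$ gives $F(\infty)\le\varphi_a(S,o)F(\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
The conductances are stochastically increasing in $a$. By \eqref{wired} and Lemma~\ref{mono}, $a\theta(a)$ is therefore non-decreasing. Let $a_c=\inf\{a:\theta(a)>0\}$. Lemma~\ref{criterion} with $S=\{0\}$, together with \eqref{edge}, shows that $a_c>0$.

By Theorem~\ref{th1}, for $a\ge a_0$,
\begin{equation}\label{open}
\theta(a)>0\quad\Longleftrightarrow\quad p_n>Kn^{-\alpha}\text{ for some }n .
\end{equation}
As $a\to\infty$, $p_n$ converges to the corresponding probability for the Markovian walk with step law $J$. That walk is transient since $\sigma<d$, so the limit is bounded below uniformly in $n$. Hence $a_c<\infty$.

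Now take $a_0<a_c$. The right side of \eqref{open} is an open condition on $a$, so $\theta(a_c)=0$. Finally, $\theta=\inf_np_n$ is upper semicontinuous, so it tends to $0$ at $a_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
By Lemma~\ref{criterion} and continuity, $\varphi_{a_c}(\Lambda_L,o)\ge1$ for all $o\in\Lambda_L$. We sum over $o$, as in the isoperimetric argument of B\"aumler and Berger for percolation \cite{BB}. Using $\tau_{\Lambda_L}(o,x)\le\tau(x-o)$, \eqref{edge} and $\sigma<1$, we get
\[
|\Lambda_L|\le C\sum_{x\in\Lambda_L}(L+1-|x|)^{-\sigma}\sum_{y\in\Lambda_{2L}}\tau(y)\le CL^{d-\sigma}\sum_{y\in\Lambda_{2L}}\tau(y).
\]
This gives the first inequality.

For the second one, apply Lemma~\ref{harnack} to the set $\Lambda_{2L}$ in the graph induced on $\Lambda_N$. Average over $W$ and let $N\to\infty$. The left side tends to
\[
\sum_{x,y\in\Lambda_{2L}}\tau(y-x)\ge|\Lambda_L|\sum_{x\in\Lambda_L}\tau(x).
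\]
On the right side, we use $1\wedge w_{x,y}\le w_{x,y}$ for $x\ne y$. The walk is recurrent at $a_c$, so the event $\{y-x\in\ccc\}$ is a.s.\ decided in finite time. Lemma~\ref{paths} therefore gives $\E(w_{x,y})\to a_c\P(y-x\in\ccc)$. Hence
\[
\sum_{x\in\Lambda_L}\tau(x)\le C(\log L)^3\big(1+\E|\ccc\cap\Lambda_{4L}|\big).
\]
The term $1$ can be absorbed, since $\E|\ccc\cap\Lambda_1|>0$.
\end{proof}

\begin{rmk}\label{rk:open}
We expect that $\delta=(d+\sigma)/(d-\sigma)$ and $2-\eta=\sigma$ for all $\sigma<1$, so that the exponent in Theorem~\ref{th1} and the one in the first inequality of Theorem~\ref{th3} are both sharp. We have not proved this. One would need to show that $\E|\ccc\cap\Lambda_L|$ is not dominated by rare excursions with many more than $L^{(d+\sigma)/2}$ points in $\Lambda_L$. For percolation this follows from the BK inequality \cite{H21}, and we lack a substitute. For nearest-neighbour weights, Step 2 of Lemma~\ref{apriori} fails, since two large excursions in the same cube need not be joined by an edge.
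\end{rmk}

\end{document}
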